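# The sharp Sobolev inequality and entropy stability on Ricci shrinkers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Riemannian manifold of dimension $n\ge3$ satisfies $Y(M)\ge e^{2\nu/n}Y(S^n)$, where $Y$ is the Yamabe constant and $\nu$ is Perelman's entropy. Thus the logarithmic Sobolev inequality at all scales implies the Sobolev inequality with no loss in the constant. On complete Ricci shrinkers this gives the Li–Wang Sobolev inequality with the optimal dimensional constant and a smaller scalar curvature term. The resulting bound on $Y$ is attained only by the Gaussian shrinker. We also strengthen the Li–Wang logarithmic Sobolev inequality by a quadratic remainder, and find the exact second-order behaviour of $\mu(g,\tau)$ at $\tau=1$. No curvature bound is assumed.

## 1. Introduction

Let $(M^n,g)$ be a connected Riemannian manifold without boundary, with scalar curvature $R$. A *test function* is a nonzero, compactly supported Lipschitz function. Put $F(u)=\int(4|\nabla u|^2+Ru^2)\,dV$. For test functions with $\int u^2dV=1$, define
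$$
\mathcal W(u,\tau)=\tau F(u)-\int u^2\log u^2\,dV-n-\frac n2\log(4\pi\tau).
$$
Following Perelman [P], set $\mu(g,\tau)=\inf_u\mathcal W(u,\tau)$ and $\nu(g)=\inf_{\tau>0}\mu(g,\tau)$. For $n\ge3$ let $2^*=\frac{2n}{n-2}$ and
$$
Y(M)=\inf_u\frac{\int\big(\frac{4(n-1)}{n-2}|\nabla u|^2+Ru^2\big)dV}{\|u\|_{2^*}^2},\qquad S(M)=\inf_u\frac{F(u)}{\|u\|_{2^*}^2}.
$$
All these infima may be taken over $u\ge0$. By Aubin and Talenti [A, Tl],
$$
Y_n:=Y(\mathbb R^n)=Y(S^n)=4\pi n(n-1)\Big(\frac{\Gamma(n/2)}{\Gamma(n)}\Big)^{2/n},\qquad S_n:=S(\mathbb R^n)=\frac{n-2}{n-1}Y_n .
$$

A *Ricci shrinker* is a complete manifold $(M,g)$ with a function $f$ such that $\mathrm{Ric}+\nabla^2f=\frac12g$, normalized by $R+|\nabla f|^2=f$. We write
$$
e^{\boldsymbol\mu}=\int(4\pi)^{-n/2}e^{-f}dV,\qquad u_0=(4\pi)^{-n/4}e^{-(f+\boldsymbol\mu)/2},\qquad \bar R=\int Ru_0^2\,dV .
$$
The only flat shrinker is the Gaussian shrinker $\mathbb R^n$, which has $\boldsymbol\mu=0$.

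### Previous results

Carrillo and Ni [CN] proved that $\mu(g,1)=\boldsymbol\mu$. H. Li, Y. Li and Wang [LLW] treated all scales on compact shrinkers. The general result is the first main theorem of Li and Wang.

**Theorem LW** ([LW, Theorem 1.1]). *On a Ricci shrinker, $\mu(g,\tau)$ is continuous, nonincreasing on $(0,1]$ and nondecreasing on $[1,\infty)$, and $\nu(g)=\boldsymbol\mu$. If $n\ge3$, then for some constant $C(n)$,*
$$
\|u\|_{2^*}^2\le C(n)\,e^{-2\boldsymbol\mu/n}\int(4|\nabla u|^2+Ru^2)\,dV.\tag{1.1}
$$

Wu [W] later showed that (1.1) is equivalent, up to constants, to Nash, Faber–Krahn and heat kernel inequalities. Local estimates in terms of the Nash entropy were obtained by Chan, Ma and Zhang [CMZ] for the Sobolev inequality, and by Li and Wang [LW2] for non-collapsing and the heat kernel. The analogue of (1.1) along closed Ricci flows is due to Ye [Y] and Q. Zhang [Z].

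The standard ways to pass from an entropy bound to a Sobolev inequality are heat kernel estimates with interpolation [D] and truncation [BCLS]. Both lose a dimensional factor. To my knowledge, the optimal $C(n)$ in (1.1) was not known.

Sharp Sobolev constants are known in other settings, where they come from the geometry directly. Examples are manifolds with $\mathrm{Ric}\ge0$ [Br, BK] and minimal immersions [XZ]. Case [C] studied weighted Yamabe constants, which interpolate between $Y$ and $\nu$.

### New results

**Theorem 1.** *Let $(M^n,g)$, $n\ge3$, be any Riemannian manifold, not necessarily complete, with $\nu(g)>-\infty$. Then*
$$
Y(M)\ge e^{2\nu(g)/n}\,Y_n .\tag{1.2}
$$
*Moreover,*
$$
e^{\nu(g)}=\inf_{N\ge0}\Big(\frac{Y(M\times\mathbb R^N)}{Y_{n+N}}\Big)^{\frac{n+N}2}=\lim_{N\to\infty}\Big(\frac{Y(M\times\mathbb R^N)}{Y_{n+N}}\Big)^{\frac{n+N}2}.\tag{1.3}
$$

**Theorem 2.** *On a Ricci shrinker of dimension $n\ge3$, every test function satisfies*
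$$
\|u\|_{2^*}^2\le \frac{e^{-2\boldsymbol\mu/n}}{S_n}\int\Big(4|\nabla u|^2+\frac{n-2}{n-1}Ru^2\Big)dV .\tag{1.4}
$$
*More precisely,*
$$
e^{\boldsymbol\mu}\le\Big(\frac{Y(M)}{Y_n}\Big)^{n/2}\le\Big(\frac{S(M)}{S_n}\Big)^{n/2}\le4e^{\boldsymbol\mu},\tag{1.5}
$$
*and the first inequality is an equality only for the Gaussian shrinker.*

Since $R\ge0$ on shrinkers, (1.4) implies (1.1) with $C(n)=1/S_n$. The Gaussian shrinker shows that no smaller constant is possible.

By (1.5), the entropy determines the best Sobolev constant of each individual shrinker to within a factor $4^{2/n}$. By (1.3), the first inequality in (1.5) is asymptotically an equality on $M\times\mathbb R^N$, for every shrinker $M$.

The next theorem improves the entropy part of Theorem LW.

**Theorem 3.** *Let $(M,g,f)$ be a nonflat Ricci shrinker. Then $\bar R>0$, and there is $c=c(M,g)>0$ with the following properties.*

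*(i) For all $\tau>0$ we have $\mu(g,\tau)\ge\boldsymbol\mu+c\min\{1,(\tau-1)^2\}$. As $\tau\to1$,*
$$
\mu(g,\tau)=\boldsymbol\mu+\tfrac12\bar R\,(\tau-1)^2+o\big((\tau-1)^2\big).\tag{1.6}
$$

*(ii) If $M$ does not split off a line isometrically, then for all $\tau>0$ and all test functions $u\ge0$ with $\int u^2dV=1$,*
$$
\mathcal W(u,\tau)\ge\boldsymbol\mu+c\Big(\int(u-u_0)^2dV+\min\{1,(\tau-1)^2\}\Big).\tag{1.7}
$$

The hypothesis in (ii) is necessary, because translating $u_0$ along a Euclidean factor gives other minimizers. The constant $c$ comes from a compactness argument and is not explicit.

Quantitative stability of logarithmic Sobolev inequalities is studied in [DEFFL] for the Gaussian measure, and in [FV, KP] for the Bakry–Émery inequality. On a shrinker, the latter corresponds to the single scale $\tau=1$.

### Method

Write $u=\psi^{-(n-2)/2}$ and apply the logarithmic Sobolev inequality to $e^{-s\psi/2}$ for every $s>0$. The scale $\tau(s)$ is chosen by a one-dimensional transport map. Integrating in $s$ produces exactly the conformal Laplacian and the constant $Y_n$.

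The transport approach to sharp Sobolev constants is that of [CNV]. Laplace representations of the Euclidean extremals are classical, and are used in [XZ] to build target measures. Here we apply the representation to an arbitrary test function and transport only the parameter $s$.

The proof of Theorem 3 follows the scheme of Bianchi and Egnell [BE]. Compactness comes from Perelman's monotonicity formula and a no-dichotomy argument in the manner of Lions [L].

Throughout, $\Psi(t)=t-1-\log t\ge0$ for $t>0$.

## 2. From entropy to Sobolev without loss

We work with an arbitrary continuous potential $P$ on $M$. Let $\mathcal W_P$, $\mu_P(\tau)$ and $\nu_P$ be defined as above, with $P$ in place of $R$.

Fix $n\ge3$ and a real number $m\ge0$. Put $k=n+m$ and $\alpha=\frac n2+m>1$. For a test function $u\ge0$, let $\psi=u^{-2/(k-2)}$ on $\Omega=\{u>0\}$, and let $\psi=+\infty$ elsewhere. Define
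$$
J_j=\int\psi^{-j}dV,\qquad E=\int\Big(\frac{4(k-1)}{k-2}|\nabla u|^2+Pu^2\Big)dV,\qquad Q_m(u)=\frac{E\,J_{k-1}^{2m/n}}{J_k^{(2m+n-2)/n}},
$$
and
$$
\Lambda_m=\frac{2\pi n(k-1)(k-2)}{\alpha-1}\Big(\frac{\Gamma(\alpha)}{\Gamma(k)}\Big)^{2/n}\Big(\frac{k-1}{\alpha-1}\Big)^{2m/n}.
$$
The quotient $Q_m$ is invariant under $u\mapsto cu$ for $c>0$. For $P=R$ it is, up to normalization, the weighted Yamabe quotient of [C]. Correspondingly, $\Lambda_m$ is the sharp Euclidean Gagliardo–Nirenberg constant of Del Pino and Dolbeault [DD]. In particular, $Q_0$ is then the Yamabe quotient, and $\Lambda_0=Y_n$.

**Proposition 4.** *Suppose $\nu_P>-\infty$, and let $u\ge0$ be a test function. Then $Q_m(u)>0$. Moreover, there are $\lambda>0$ and an increasing diffeomorphism $s\mapsto\sigma(s)$ of $(0,\infty)$ such that*
$$
\frac n2\log\frac{Q_m(u)}{\Lambda_m}\ge\int\Big[\mu_P\Big(\frac{\lambda\sigma}{s^2}\Big)+\Psi\Big(\frac{s\sigma'}{\sigma}\Big)\Big]d\omega,\qquad d\omega=\frac{\sigma^{\alpha-2}e^{-\sigma}}{\Gamma(\alpha-1)}\,d\sigma .\tag{2.1}
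$$
*Since $\omega$ is a probability measure, it follows that*
$$
Q_m(u)\ge e^{2\nu_P/n}\Lambda_m.\tag{2.2}
$$

*Proof.* Multiplying $u$ by a constant, we may assume that
$$
\frac{J_{k-1}}{J_k}=\frac{k-1}{\alpha-1}.\tag{2.3}
$$

*Step 1: Laplace representation.* The function $t\mapsto\exp(-\frac s2t^{-2/(k-2)})$ extends smoothly to $[0,\infty)$ and vanishes at $0$. Hence $w_s=e^{-s\psi/2}$ is a test function for each $s>0$. Put
$$
Z(s)=\int w_s^2\,dV,\qquad \mathcal E(s)=\int(4|\nabla w_s|^2+Pw_s^2)\,dV=\int_\Omega(s^2|\nabla\psi|^2+P)e^{-s\psi}dV .
$$
The set $\Omega$ has finite volume and $\inf\psi>0$. So $Z$ is smooth, positive and decreasing, decays exponentially, and satisfies $Z(0+)=|\Omega|$.

We have $\int_0^\infty s^{j-1}e^{-s\psi}ds=\Gamma(j)\psi^{-j}$ for $j>0$. Also $|\nabla u|^2=\frac{(k-2)^2}4\psi^{-k}|\nabla\psi|^2$ on $\Omega$, and $\nabla u=0$ almost everywhere outside $\Omega$. Fubini's theorem therefore gives
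$$
\int_0^\infty s^{j-1}Z\,ds=\Gamma(j)J_j,\qquad\int_0^\infty s^{k-3}\mathcal E\,ds=\Gamma(k-2)E,\tag{2.4}
$$
with absolute convergence. For every $\tau>0$,
$$
\mathcal W_P\big(w_s/\sqrt Z,\tau\big)=\frac{\tau\mathcal E}Z+\log Z-\frac{sZ'}Z-n-\frac n2\log(4\pi\tau).\tag{2.5}
$$

*Step 2: transport.* Let $A=\Gamma(k)J_k$. Consider the probability densities on $(0,\infty)$
$$
p(s)=\frac{s^{k-1}Z(s)}A,\qquad q(\sigma)=\frac{\sigma^{\alpha-1}e^{-\sigma}}{\Gamma(\alpha)} .
$$
Define $\sigma(s)$ by $\int_0^{\sigma(s)}q=\int_0^sp$. This is an increasing diffeomorphism with $p=q(\sigma)\sigma'$. In the variable $s$ we have $d\omega=(\alpha-1)\sigma^{-1}p\,ds$.

Put $b=s\sigma'/\sigma$ and $z=\sigma/s$. The relation $p=q(\sigma)\sigma'$ reads
$$
\log Z=\log\frac A{\Gamma(\alpha)}+\log b+\alpha\log\sigma-\sigma-k\log s.\tag{2.6}
$$
We claim that
$$
\int\sigma\,d\omega=\alpha-1,\qquad\int z\,d\omega=1,\qquad\int\Big(b-\frac{sZ'}Z\Big)d\omega=k.\tag{2.7}
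$$
The first identity is immediate. The second integral equals $(\alpha-1)J_{k-1}/((k-1)J_k)$ by (2.4), and this is $1$ by (2.3). In the third, the integrand is positive, and
$$
\Big(b-\frac{sZ'}Z-k\Big)d\omega=-\frac{\alpha-1}A\Big(\frac{s^kZ}\sigma\Big)'ds.
$$
The function $s^kZ/\sigma$ tends to $0$ at infinity. It also tends to $0$ as $s\to0$, because there $\sigma^\alpha$ is comparable to $s^k$, and $\alpha>1$. This proves (2.7).

*Step 3: choice of scale.* For $\lambda>0$ let $\tau(s)=\lambda\sigma/s^2$, and let $\mathcal W(s)$ be the value of (2.5) at $\tau=\tau(s)$. Substitute (2.6), and use $\alpha-\frac n2=k-n=m$. This gives
$$
\mathcal W(s)+\Psi(b)+m\Psi(z)=\frac{\tau\mathcal E}Z+\Big(b-\frac{sZ'}Z\Big)+m(z-1)-\sigma-n-1+\log\frac A{\Gamma(\alpha)(4\pi\lambda)^{n/2}} .
$$
By (2.4), $\int\tau\mathcal EZ^{-1}d\omega=\lambda X$, where
$$
X=\frac{(\alpha-1)E}{(k-1)(k-2)J_k}.
$$
Integrating and using (2.7), we obtain the identity
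$$
\int\big[\mathcal W(s)+\Psi(b)+m\Psi(z)\big]d\omega=\lambda X-\frac n2+\log\frac A{\Gamma(\alpha)(4\pi\lambda)^{n/2}}.\tag{2.8}
$$
The left side is at least $\nu_P$ for every $\lambda$. Letting $\lambda\to\infty$ shows that $X>0$.

Now take $\lambda=n/(2X)$. By (2.3), the right side of (2.8) becomes
$$
\frac n2\log\Big[\frac X{2\pi n}\Big(\frac A{\Gamma(\alpha)}\Big)^{2/n}\Big]=\frac n2\log\frac{Q_m(u)}{\Lambda_m}.
$$
Since $\mathcal W(s)\ge\mu_P(\tau(s))$ and $\Psi(z)\ge0$, this proves (2.1). ∎

Taking $m=0$ and $P=R$ proves (1.2). For $m>0$, (2.2) and Theorem LW give the Gagliardo–Nirenberg inequalities $Q_m\ge e^{2\boldsymbol\mu/n}\Lambda_m$ on every shrinker.

The term $\Psi(b)$ in (2.1) penalizes any attempt to keep $\tau(s)$ near one scale. This gives a criterion for strict inequality.

**Lemma 5.** *Suppose $\nu(g)>-\infty$, and that for some $\delta>0$ we have $\mu(g,\tau)\ge\nu(g)+\delta$ whenever $\tau\notin[\frac12,2]$. Then*
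$$
\frac n2\log\frac{Y(M)}{Y_n}\ge\nu(g)+c_n\min\Big\{\delta,\frac1{12}\Big\},
$$
*where $c_n>0$ depends only on $n$.*

*Proof.* Fix $u$ and apply (2.1) with $m=0$, in the variable $t=\log\sigma$. On $[0,6]$ we have $d\omega\ge c_n\,dt$. The scale $\tau=\lambda\sigma/s^2$ satisfies
$$
\frac{d\log\tau}{dt}=1-\frac2b.
$$
If $\tau\notin[\frac12,2]$ on all of $[0,1]$, or on all of $[5,6]$, then the right side of (2.1) is at least $\nu+c_n\delta$.

Otherwise $\tau\in[\frac12,2]$ at some $t_1\in[0,1]$ and at some $t_2\in[5,6]$. Then
$$
\int_{t_1}^{t_2}\Big(1-\frac1b\Big)dt=\frac12\Big(t_2-t_1+\log\frac{\tau(t_2)}{\tau(t_1)}\Big)\ge\frac{4-\log4}2>1 .
$$
Comparing derivatives for $b\ge1$ shows that $\Psi(b)\ge\frac12(1-1/b)_+^2$. By Cauchy–Schwarz, $\int_0^6\Psi(b)\,dt\ge\frac1{12}$. So the right side of (2.1) is at least $\nu+c_n/12$. Now take the infimum over $u$. ∎

Proposition 4 also gives explicit constants in the Sobolev inequality of [Y, Z].

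**Corollary 6.** *Let $g(t)$ be a Ricci flow on a closed manifold of dimension $n\ge3$, with $R\ge-K$ at $t=0$, where $K\ge0$. For $t\ge0$ and $r>0$, let $\nu_0=\inf_{0<\tau\le t+r^2}\mu(g(0),\tau)$. Then at time $t$,*
$$
e^{2\nu_0/n}Y_n\|u\|_{2^*}^2\le\int\Big(\frac{4(n-1)}{n-2}|\nabla u|^2+\Big(R+K+\frac n{2r^2}\Big)u^2\Big)dV .
$$

*Proof.* Let $P=R+K+n/(2r^2)$. For $\tau\le r^2$, Perelman's monotonicity [P] gives $\mu_P(\tau)\ge\mu(g(t),\tau)\ge\mu(g(0),\tau+t)\ge\nu_0$.

The bound $R\ge-K$ is preserved by the flow, so $P\ge n/(2r^2)$. Hence $\partial_\tau\mathcal W_P(u,\tau)\ge0$ for $\tau\ge r^2$. Thus $\nu_P\ge\nu_0$, and (2.2) applies. ∎

## 3. Products with Euclidean space

We recall the standard tensorization property.

**Lemma 7.** *The manifolds $M$ and $M\times\mathbb R^N$ have the same function $\tau\mapsto\mu(\cdot,\tau)$.*

*Proof.* By Gross's inequality [G], $\mu(\mathbb R^N,\tau)=0$. The functional $\mathcal W$ is additive on product functions, which gives $\mu(M\times\mathbb R^N,\tau)\le\mu(g,\tau)$.

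Conversely, let $U(x,y)$ be a normalized test function on the product, and let $w(y)=\|U(\cdot,y)\|_2$. Then $|\nabla w|^2\le\int_M|\nabla_yU|^2dV$ almost everywhere. Where $w(y)>0$, apply the definition of $\mu(g,\tau)$ to $U(\cdot,y)/w(y)$. Multiply by $w(y)^2$ and integrate in $y$. The result is
$$
\mathcal W(U,\tau)\ge\mu(g,\tau)+\mathcal W_{\mathbb R^N}(w,\tau)\ge\mu(g,\tau).\qquad∎
$$

*Proof of (1.3).* By (1.2) and Lemma 7, each term of the sequence in (1.3) is at least $e^{\nu(g)}$. It remains to bound the upper limit. We use Bakry's dimension-raising test functions; see [BGL, C].

Fix a test function $u\ge0$ with $\int u^2dV=1$, and put $\mathcal H=\int u^2\log u^2\,dV$. Since $\nu(g)>-\infty$, we have $F(u)>0$ and
$$
\inf_{\tau>0}\mathcal W(u,\tau)=\frac n2\log\frac{F(u)}{2\pi en}-\mathcal H.\tag{3.1}
$$
Let $N\ge1$ and $d=n+N$. Use the notation of Section 2 with $P=R$ and $m=N/2$. For $\ell>0$ put
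$$
U(x,y)=\big(\psi(x)+|y|^2/\ell^2\big)^{-(d-2)/2}.
$$
Replacing $\psi$ by $\psi+|y|^2/\ell^2$ turns $Z$ into $(\pi\ell^2/s)^mZ$, and $\mathcal E$ into $(\pi\ell^2/s)^m(\mathcal E+2Ns\ell^{-2}Z)$. The computation leading to (2.4) gives
$$
\Gamma(d)\int U^{\frac{2d}{d-2}}=(\pi\ell^2)^m\,\Gamma(k)J_k,
$$
$$
\Gamma(d-2)\int\Big(\frac{4(d-1)}{d-2}|\nabla U|^2+RU^2\Big)=(\pi\ell^2)^m\Big[\Gamma(k-2)E+\frac{2N}{\ell^2}\Gamma(k-1)J_{k-1}\Big].
$$
The function $U$ is locally Lipschitz because $d\ge k$, and it lies in $W^{1,2}$. Cutting off in $y$ shows that its Yamabe quotient is at least $Y(M\times\mathbb R^N)$. By the two formulas above, the minimum of this quotient over $\ell$ is
$$
c(n,N)\,E^{n/d}J_{k-1}^{N/d}J_k^{-(d-2)/d}=c(n,N)\,Q_m(u)^{n/d}.
$$

To identify $c(n,N)$, make the same calculation for $\psi=1+|x|^2$ on $\mathbb R^n$. There $Z=(\pi/s)^{n/2}e^{-s}$ and $\mathcal E=2nsZ$, so (2.4) gives $Q_m=\Lambda_m$. The minimum over $\ell$ is $Y_d$, attained by the Aubin–Talenti function at $\ell=1$. Hence $c(n,N)=Y_d\Lambda_m^{-n/d}$, and
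$$
\frac d2\log\frac{Y(M\times\mathbb R^N)}{Y_d}\le\frac n2\log\frac{Q_m(u)}{\Lambda_m}.\tag{3.2}
$$

As $m\to\infty$, we have $\Lambda_m\to2\pi en$ and $E\to F(u)$. Also
$$
J_{k-1}=1+\frac{\mathcal H}m+O(m^{-2}),\qquad J_k=1+\frac{2\mathcal H}m+O(m^{-2}).
$$
Thus $Q_m(u)\to F(u)e^{-2\mathcal H/n}$, and the right side of (3.2) tends to the quantity (3.1). Taking the infimum over $u$ completes the proof of Theorem 1. ∎

## 4. Stability of the entropy

### 4.1 Preliminaries

Let $(M,g,f)$ be a shrinker. Put
$$
dv=u_0^2\,dV,\qquad L=\Delta-\langle\nabla f,\nabla\cdot\rangle,\qquad\bar f=f-\frac n2.
$$
In this section, unmarked integrals are taken against the probability measure $v$, and $\|\cdot\|$ is the norm of $L^2(v)$. Besides Theorem LW, we use the following known facts.

* **(a)** $R\ge0$ [Ch]. In particular, $|\nabla f|^2\le f$.
* **(b)** The function $f$ is proper with quadratic growth, and volume grows at most polynomially [CaZ]. So all powers of $f$ and of the distance function are $v$-integrable.
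* **(c)** Suppose $\nabla^2h=cg$ on a complete manifold, with $c$ constant. If $c\ne0$, the manifold is Euclidean [Ts]. If $c=0$ and $h$ is nonconstant, it splits off a line.
* **(d)** The spectrum of $-L$ on $L^2(v)$ is discrete. Its first nonzero eigenvalue satisfies $\lambda_1\ge\frac12$, with equality only if $M$ splits off a line [ChZ].
* **(e)** The semigroup $e^{sL}$ is Markov and $v$-symmetric. For $\rho\in\mathbb R+C_c^\infty(M)$ it satisfies $|\nabla e^{sL}\rho|\le e^{-s/2}\sup|\nabla\rho|$ [BGL, Chapter 3].

The soliton identities give $L\bar f=-\bar f$ and $LR=R-2|\mathrm{Ric}|^2$. By the second, $R\equiv0$ forces $\nabla^2f=g/2$. So (a) and (c) give $\bar R>0$ on every nonflat shrinker. The first identity gives, for $\xi\in W^{1,2}(v)$,
$$
\int\bar f=0,\qquad\int\langle\nabla f,\nabla\xi\rangle=\int\bar f\xi,\qquad\|\bar f\|^2=\int|\nabla f|^2=\frac n2-\bar R.\tag{4.1}
$$

Let $\mathcal A$ be the set of bounded Lipschitz functions $\varphi\ge0$ with $\|\varphi\|=1$. Put
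$$
T_\tau(\xi)=\int\big(4\tau|\nabla\xi|^2-(\tau-1)\bar f\xi^2\big),\qquad\mathcal D(\varphi,\tau)=T_\tau(\varphi)-\int\varphi^2\log\varphi^2+\frac n2\Psi(\tau).
$$
For $\varphi\in\mathcal A$, (4.1) gives $F(\varphi u_0)=\int(4|\nabla\varphi|^2-\bar f\varphi^2)+\frac n2$. Therefore
$$
\mathcal W(\varphi u_0,\tau)=\boldsymbol\mu+\mathcal D(\varphi,\tau).
$$
By cutting off and using Theorem LW, we get $\inf_{\mathcal A}\mathcal D(\cdot,\tau)=\mu(g,\tau)-\boldsymbol\mu\ge0$. In homogeneous form, every bounded Lipschitz function $\xi$ satisfies
$$
T_\tau(\xi)+\frac n2\Psi(\tau)\|\xi\|^2\ge\int\xi^2\log\xi^2-\|\xi\|^2\log\|\xi\|^2.\tag{4.2}
$$

Fix $o\in M$ and let $B_r=B(o,r)$. Put $\eta_1=\cos\vartheta$ and $\eta_2=\sin\vartheta$, where $\vartheta=\frac\pi2\min\{1,(d(o,\cdot)/r-1)_+\}$. Then $\eta_1^2+\eta_2^2=1$ and $|\nabla\eta_1|^2+|\nabla\eta_2|^2\le3r^{-2}$. So for $\tau\le2$,
$$
T_\tau(\xi)\ge T_\tau(\eta_1\xi)+T_\tau(\eta_2\xi)-24r^{-2}\|\xi\|^2.\tag{4.3}
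$$

### 4.2 Compactness of minimizing sequences

**Lemma 8.** *Let $\varphi_i\in\mathcal A$ and $\tau_i\in[\frac12,2]$ satisfy $\mathcal D(\varphi_i,\tau_i)\to0$. If $\varphi_i^2$ converges locally uniformly to a constant $\beta$, then $\beta\in\{0,1\}$.*

*Proof.* Fatou's lemma gives $\beta\le1$. Let $m_j=\|\eta_j\varphi_i\|^2$, so that $m_1+m_2=1$. Apply (4.2) to $\eta_1\varphi_i$ and $\eta_2\varphi_i$, add, and use (4.3). Since $\sum_j\eta_j^2\log\eta_j^2\ge-\log2$, we get
$$
\mathcal D(\varphi_i,\tau_i)+\frac{24}{r^2}+(\log2)\int_{B_{2r}\setminus B_r}\varphi_i^2\ \ge\ -m_1\log m_1-m_2\log m_2 .
$$
Let $i\to\infty$ and then $r\to\infty$. The left side tends to $0$, and $m_1\to\beta$. Hence $-\beta\log\beta-(1-\beta)\log(1-\beta)\le0$. ∎

The next lemma is Perelman's monotonicity formula, written on the fixed manifold $(M,g)$. We include a proof because the curvature may be unbounded.

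**Lemma 9.** *Let $\rho_0\in\mathbb R+C_c^\infty(M)$ be positive with $\int\rho_0=1$, and let $\tau>0$. Put $\rho(s)=e^{sL}\rho_0$ and $\theta(s)=1+(\tau-1)e^{-s}$. Then for all $s_1\ge0$,*
$$
\mathcal D\big(\sqrt{\rho(s_1)},\theta(s_1)\big)+\int_0^{s_1}2\theta\int\Big|\nabla^2\log\rho-\frac{\theta-1}{2\theta}g\Big|^2\rho\,dv\,ds=\mathcal D(\sqrt{\rho_0},\tau).
$$

*Proof.* By (e), $\rho$ lies between two positive constants and has bounded gradient. Let $h=\log\rho$, and put
$$
H=\int\rho h,\qquad I=\int\rho|\nabla h|^2,\qquad D=\int\rho|\nabla^2h|^2,\qquad a=\int\bar f\rho .
$$
The chain rule and Bochner's formula give
$$
(\partial_s-L)(\rho h)=-\rho|\nabla h|^2,\qquad(\partial_s-L)(\rho|\nabla h|^2)=-2\rho|\nabla^2h|^2-\rho|\nabla h|^2 .
$$
Let $\chi_j=\chi(f/j)$, where $\chi$ is smooth and nonincreasing, equals $1$ on $[0,1]$, and vanishes on $[2,\infty)$. Then $|\nabla\chi_j|+|L\chi_j|\le C\mathbf 1_{\{f\ge j\}}$. Hence $\int\chi_jLG=\int GL\chi_j\to0$ for every bounded smooth $G$, at a rate depending only on $\sup|G|$.

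Integrate the two equations against $\chi_j$ and in time, and let $j\to\infty$, using monotone convergence for the Hessian term. We find that $D$ is locally integrable on $[0,\infty)$, and that
$$
H'=-I,\qquad I'=-I-2D
$$
in the integrated sense. Testing $\partial_s\rho=L\rho$ against $\chi_j\bar f$ gives $a'=-a$ in the same way.

Next, $\rho\Delta h=L\rho+\langle\nabla f,\nabla\rho\rangle-\rho|\nabla h|^2$. With (4.1), this gives $\int\rho\Delta h=a-I$ whenever $D<\infty$.

Finally, $\mathcal D(\sqrt\rho,\theta)=\theta I-H-(\theta-1)a+\frac n2\Psi(\theta)$ and $\theta'=1-\theta$. So almost everywhere,
$$
\frac{d\mathcal D}{ds}=-2\theta D+2(\theta-1)(a-I)-\frac{n(\theta-1)^2}{2\theta}=-2\theta\int\Big|\nabla^2h-\frac{\theta-1}{2\theta}g\Big|^2\rho .\qquad∎
$$

**Proposition 10.** *Suppose $M$ does not split off a line. Let $\varphi_i\in\mathcal A$ and $\tau_i\in[\frac12,2]$ satisfy $\mathcal D(\varphi_i,\tau_i)\to0$. Then $\tau_i\to1$ and $\|\varphi_i-1\|\to0$.*

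*Proof.* We may assume that $\varphi_i^2$ is positive and belongs to $\mathbb R+C_c^\infty(M)$. Indeed, we can cut off, mollify, add a small constant and normalize. This changes both $\mathcal D(\varphi_i,\tau_i)$ and $\varphi_i\in L^2(v)$ arbitrarily little.

Let $\rho_i(s)$ and $\theta_i(s)$ be as in Lemma 9, with initial data $\varphi_i^2$ and $\tau_i$.

**Claim.** *Let $s_i\ge s_*>0$. Along a subsequence, $\rho_i(s_i)$ converges locally uniformly to the constant $0$ or to the constant $1$. In the second case, $\theta_i(s_i)\to1$.*

The functions $\rho_i(s_i+\cdot)$ are positive solutions of $\partial_s\rho=L\rho$ with mass $1$. By the local mean value inequality and interior parabolic estimates, a subsequence converges locally smoothly on $M\times(-s_*,\infty)$ to a solution $\rho_\infty\ge0$. We may also assume that $\theta_i(s_i+\cdot)$ converges to a function $\theta_\infty$.

Suppose $\rho_\infty(0)\not\equiv0$. By continuity, $\rho_\infty$ is nonzero at slightly earlier times. The strong maximum principle then gives $\rho_\infty>0$ on $M\times[0,\infty)$. Since $\mathcal D\ge0$, the space-time integral in Lemma 9 tends to $0$ as $i\to\infty$, uniformly in $s_1$. Therefore
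$$
\nabla^2\log\rho_\infty=\frac{\theta_\infty-1}{2\theta_\infty}\,g\qquad\text{on }M\times[0,\infty).
$$
By (c), $\theta_\infty(0)=1$ and $\rho_\infty(0)$ is constant. Lemma 9 also gives $\mathcal D(\sqrt{\rho_i(s_i)},\theta_i(s_i))\to0$. By Lemma 8, the constant is $1$. This proves the claim.

We now exclude the limit $0$. Fix $s>0$, and suppose that $\rho_i(s)\to0$ locally uniformly along a subsequence. For each fixed $i$, (e) gives
$$
|\rho_i(o,t)-1|\le C_ie^{-t/2}\int d(o,\cdot)\longrightarrow0\qquad(t\to\infty).
$$
So for large $i$ in the subsequence there is $s_i>s$ with $\rho_i(o,s_i)=\frac12$. This contradicts the claim. Hence $\tau_i\to1$, and $\rho_i(s)\to1$ locally uniformly for every $s>0$.

It remains to return to $s=0$. For $\chi\in C_c^\infty(M)$ we have
$$
\Big|\int\chi\,(\rho_i(s)-\varphi_i^2)\Big|\le s\sup|L\chi|.
$$
Letting $i\to\infty$ and then $s\to0$ gives $\int\chi\varphi_i^2\to\int\chi$. Moreover, $u_i=\varphi_iu_0$ satisfies
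$$
\frac{\tau_i}2F(u_i)=\mathcal W(u_i,\tau_i)-\mathcal W\Big(u_i,\frac{\tau_i}2\Big)+\frac n2\log2\le\mathcal D(\varphi_i,\tau_i)+\frac n2\log2 .
$$
Since $R\ge0$, the functions $\varphi_i$ are bounded in $W^{1,2}_{\rm loc}$. By Rellich's theorem they are precompact in $L^2_{\rm loc}$. Every limit point is nonnegative and has square $1$, so $\varphi_i\to1$ in $L^2_{\rm loc}$. Since $\|\varphi_i\|=\|1\|$, the convergence holds in $L^2(v)$. ∎

### 4.3 The second-order estimate

For $t\ge-1$, define the continuous function $\kappa$ by
$$
t^2\kappa(t)=(1+t)^2\log(1+t)^2-(1+t)^2+1.
$$
Then $\kappa\ge0$ and $\kappa(0)=2$. Also $\kappa(t)=\log t^2-1+o(1)$ as $t\to\infty$, so
$$
e^{\kappa(t)}\le C_0(1+t^2).\tag{4.4}
$$
For $\varphi=1+\zeta\in\mathcal A$ and $\tau=1+\varepsilon$, we have $\int\zeta=-\frac12\|\zeta\|^2$ and the exact formula
$$
\mathcal D(\varphi,\tau)=T_\tau(\zeta)-\int\kappa(\zeta)\zeta^2-2\varepsilon\int\bar f\zeta+\frac n2\Psi(\tau).\tag{4.5}
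$$
Let $\mathcal B(\xi)=\int(4|\nabla\xi|^2-2\xi^2)$. By (4.1), we can complete the square:
$$
\mathcal B(\xi)-2\varepsilon\int\bar f\xi+\frac n4\varepsilon^2=\mathcal B\Big(\xi-\frac\varepsilon2\bar f\Big)+\frac12\bar R\varepsilon^2.\tag{4.6}
$$

**Lemma 11.** *Suppose $M$ does not split off a line, and put $\gamma=4\lambda_1-2>0$. Let $\varphi_i=1+\zeta_i\in\mathcal A$ and $\tau_i=1+\varepsilon_i$, with $e_i:=\varepsilon_i^2+\|\zeta_i\|^2\to0$. Then*
$$
\mathcal D(\varphi_i,\tau_i)\ge\frac12\bar R\varepsilon_i^2+\gamma\Big\|\zeta_i-\frac{\varepsilon_i}2\bar f\Big\|^2-o(e_i).
$$

*Proof.* Put $G_i=\kappa(\zeta_i)$ and $\mathcal B_i(\xi)=T_{\tau_i}(\xi)-\int G_i\xi^2$. We drop the index $i$ from $\zeta$, $\varepsilon$, $\tau$ and $e$. Fix a large $r$ and let $\xi_j=\eta_j\zeta$. By (4.3) and (4.5),
$$
\mathcal D\ge\mathcal B_i(\xi_1)+\mathcal B_i(\xi_2)-2\varepsilon\int\bar f\zeta+\frac n4\varepsilon^2-\frac{24}{r^2}e-o(e).\tag{4.7}
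$$

*The outer part.* If $\xi_2\not\equiv0$, Jensen's inequality for the probability measure $\xi_2^2\,dv/\|\xi_2\|^2$ gives
$$
\int G_i\xi_2^2\le\int\xi_2^2\log\frac{\xi_2^2}{\|\xi_2\|^2}+\|\xi_2\|^2\log\int_{M\setminus B_r}e^{G_i}.
$$
Combining this with (4.2) and (4.4), we get
$$
\mathcal B_i(\xi_2)\ge-\Big[\frac n2\Psi(\tau)+\log\Big(C_0\big(v(M\setminus B_r)+\|\zeta\|^2\big)\Big)\Big]\|\xi_2\|^2 .
$$
So for all large $r$ and $i$,
$$
\mathcal B_i(\xi_2)\ge\gamma\|\xi_2\|^2.\tag{4.8}
$$
This is trivially true if $\xi_2\equiv0$.

*The inner part.* We have $G_i\to2$ in measure, and $G_i$ is bounded in $L^{2n}(v)$ by (4.4). Hence $G_i\to2$ in $L^n(v)$. The function $\xi_1$ is supported in the fixed compact set $\overline{B_{2r}}$, where $\bar f$ is bounded. Hölder's inequality and the local embedding $W^{1,2}\subset L^{2n/(n-1)}$ therefore give numbers $\delta_i\to0$ with
$$
\mathcal B_i(\xi_1)\ge\mathcal B(\xi_1)-\delta_i\big(4\|\nabla\xi_1\|^2+\|\xi_1\|^2\big)=(1-\delta_i)\mathcal B(\xi_1)-3\delta_i\|\xi_1\|^2.
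$$
By (d), $\mathcal B(\xi)\ge\gamma\|\xi\|^2-4\lambda_1(\int\xi)^2$ on $W^{1,2}(v)$. With (4.6), this yields
$$
\mathcal B(\xi_1)\ge2\varepsilon\int\bar f\xi_1+\Big(\frac{\bar R}2-\frac n4\Big)\varepsilon^2+\gamma\Big\|\xi_1-\frac\varepsilon2\bar f\Big\|^2-4\lambda_1\Big(\int\xi_1\Big)^2.\tag{4.9}
$$
The right side of (4.9) is $O(e)$. So it is also a lower bound for $\mathcal B_i(\xi_1)$, up to an error $o(e)$.

*Conclusion.* Since $\xi_1^2+\xi_2^2=\zeta^2$,
$$
\Big\|\xi_1-\frac\varepsilon2\bar f\Big\|^2+\|\xi_2\|^2=\Big\|\zeta-\frac\varepsilon2\bar f\Big\|^2+\varepsilon\int\bar f(\zeta-\xi_1).
$$
Inserting the two estimates into (4.7) gives
$$
\mathcal D\ge\frac12\bar R\varepsilon^2+\gamma\Big\|\zeta-\frac\varepsilon2\bar f\Big\|^2+(\gamma-2)\varepsilon\int\bar f(\zeta-\xi_1)-4\lambda_1\Big(\int\xi_1\Big)^2-\frac{24}{r^2}e-o(e).
$$
Let $\beta(r)^2=\int_{M\setminus B_r}(1+\bar f^2)$, so that $\beta(r)\to0$ as $r\to\infty$. By Cauchy–Schwarz,
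$$
\Big|\int\bar f(\zeta-\xi_1)\Big|\le\beta(r)\|\zeta\|,\qquad\Big|\int\xi_1\Big|\le\frac12\|\zeta\|^2+\beta(r)\|\zeta\|.
$$
So the error terms are at most $C(\beta(r)+r^{-2})e+o(e)$ in absolute value, with $C$ independent of $r$. Let $i\to\infty$ and then $r\to\infty$. ∎

### 4.4 Proof of Theorem 3

Assume first that $M$ does not split off a line.

*Proof of (1.7).* Suppose (1.7) fails on the range $\tau\in[\frac12,2]$ for every $c>0$. Then there are $\varphi_i=1+\zeta_i\in\mathcal A$ and $\tau_i=1+\varepsilon_i\in[\frac12,2]$ with $\mathcal D(\varphi_i,\tau_i)<e_i/i$. Since $e_i\le3$, Proposition 10 gives $e_i\to0$.

We have $\bar R>0$ and
$$
\|\zeta_i\|^2\le2\Big\|\zeta_i-\frac{\varepsilon_i}2\bar f\Big\|^2+\frac12\varepsilon_i^2\|\bar f\|^2.
$$
So Lemma 11 gives $\mathcal D(\varphi_i,\tau_i)\ge c'e_i$ for some $c'>0$ and all large $i$. This is a contradiction. Thus (1.7) holds on $[\frac12,2]$ with some $c>0$.

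For $\tau\notin[\frac12,2]$, the monotonicity in Theorem LW gives
$$
\mu(g,\tau)\ge\min\{\mu(g,\tfrac12),\mu(g,2)\}\ge\boldsymbol\mu+\frac c4.
$$
The bracket in (1.7) is at most $3$. So (1.7) holds for all $\tau$, with $c/12$ in place of $c$. This proves (ii) and the lower bound in (i).

*Proof of (1.6).* Let $\tau_i=1+\varepsilon_i\to1$ with $\varepsilon_i\ne0$. Choose $\varphi_i\in\mathcal A$ with
$$
\mathcal D(\varphi_i,\tau_i)\le\mu(g,\tau_i)-\boldsymbol\mu+|\varepsilon_i|^3.
$$
The right side tends to $0$ by Theorem LW. By (1.7), which extends to $\mathcal A$ by cutting off, $e_i\le C\mathcal D(\varphi_i,\tau_i)$. Testing with $\varphi\equiv1$ gives $\mu(g,\tau_i)-\boldsymbol\mu\le\frac n2\Psi(\tau_i)$. Hence $e_i=O(\varepsilon_i^2)$, and Lemma 11 gives
$$
\mu(g,\tau_i)-\boldsymbol\mu\ge\tfrac12\bar R\varepsilon_i^2-o(\varepsilon_i^2).
$$

For the reverse inequality, fix a bounded Lipschitz function $\xi$ with $\int\xi=0$. For small $\varepsilon$, let $\varphi=(1+\varepsilon\xi)/\|1+\varepsilon\xi\|\in\mathcal A$. Then $\varphi-1=\varepsilon\xi+O(\varepsilon^2)$ in $W^{1,\infty}$. By (4.5) and (4.6),
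$$
\mathcal D(\varphi,1+\varepsilon)=\varepsilon^2\Big[\frac12\bar R+\mathcal B\Big(\xi-\frac12\bar f\Big)\Big]+o(\varepsilon^2).
$$
Such functions $\xi$ approximate $\bar f/2$ in $W^{1,2}(v)$. This proves (1.6).

*Euclidean factors.* In general, write $M=M'\times\mathbb R^j$ with $j$ maximal. Then $M'$ is nonflat and does not split off a line. The shrinker equation gives $f(x,y)=f'(x)+\frac14|y-y_0|^2$, where $(M',f')$ is a shrinker with the same $\boldsymbol\mu$ and $\bar R$. By Lemma 7, it also has the same function $\mu(\cdot,\tau)$. So (i) for $M$ follows from (i) for $M'$. ∎

## 5. Proof of Theorem 2

By Theorem LW, $\nu(g)=\boldsymbol\mu$. So (1.2) gives the first inequality in (1.5), which is equivalent to (1.4).

Equality holds there for the Gaussian shrinker. On any other shrinker, Theorem 3(i) verifies the hypothesis of Lemma 5 with $\delta=c/4$. Hence the inequality is strict.

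Since $R\ge0$, we have $S(M)\ge\frac{n-2}{n-1}Y(M)$. This is the second inequality in (1.5).

For the third, we use the classical argument with Jensen's inequality. If $\int u^2dV=1$, then
$$
\int u^2\log u^2\,dV\le\frac n2\log\|u\|_{2^*}^2\le\frac n2\log\frac{F(u)}{S(M)} .
$$
By (3.1), it follows that $S(M)\le2\pi en\,e^{2\boldsymbol\mu/n}$. The remainder in Stirling's formula for $\log\Gamma$ is decreasing, so $\Gamma(n)/\Gamma(n/2)\le2^{-1/2}(2n/e)^{n/2}$. Therefore
$$
e^{-\boldsymbol\mu}\Big(\frac{S(M)}{S_n}\Big)^{n/2}\le\Big(\frac e{2(n-2)}\Big)^{n/2}\frac{\Gamma(n)}{\Gamma(n/2)}\le\frac1{\sqrt2}\Big(\frac n{n-2}\Big)^{n/2}\le\frac{3^{3/2}}{\sqrt2}<4.\qquad∎
$$
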